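# Non-existence of conformal metrics of constant Q-curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed manifold of dimension $n\ge5$ carries metrics that are not conformal to any metric of constant $Q$-curvature. These metrics include a set that is $C^2$-open and $C^{1,\alpha}$-dense. They can be chosen with positive scalar curvature whenever the manifold admits it, and with positive curvature operator on the sphere. The same holds for the $Q$-curvature of every order $2k$ with $4\le 2k<n$, in the $C^k$ and $C^{k-1,\alpha}$ topologies. We also give counterexamples in dimensions three and four.

## 1. Introduction

Manifolds are closed and connected, metrics are smooth, and $\Delta=\operatorname{div}\nabla$. Let $A$ be the Schouten tensor and $J=\operatorname{tr}A$. Branson's $Q$-curvature [B] and the Paneitz operator are
$$Q=-\Delta J-2|A|^2+\tfrac n2J^2,\qquad Pu=\Delta^2u+\operatorname{div}\big((4A-(n-2)Jg)\nabla u\big)+\tfrac{n-4}2Qu. \tag{1.1}$$
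The Yamabe problem for $Q$-curvature asks for a metric of constant $Q$-curvature in a given conformal class.

More generally, let $k\ge2$ and $n>2k$, and put
$$m=n-2k,\qquad p=\frac{n+2k}{n-2k}.$$
The GJMS operator $P_g$ of order $2k$ [GJMS, GZ] is natural and formally self-adjoint, has leading part $(-\Delta)^k$, and satisfies
$$P_{u^{4/m}g}\,\varphi=u^{-p}P_g(u\varphi).$$
The $Q$-curvature of order $2k$ is $\frac2mP_g1$, and $k=2$ gives (1.1). The problem is to solve $P_gu=\lambda u^p$ with $u>0$ and $\lambda\in\mathbb R$.

### Previous results

Let $Y$ denote the Yamabe invariant, and first take $k=2$, $n\ge5$. Gursky and Malchiodi [GM] solved the problem when the scalar curvature is nonnegative, $Q\ge0$ and $Q\not\equiv0$. Hang and Yang [HY1] replaced the scalar curvature hypothesis by $Y>0$. By Gursky–Hang–Lin [GHL] and Li [Li], it suffices that $Y>0$ and $P>0$.

Hang [H] showed that if $Y>0$, there is a conformal metric with $Q>0$, $Q\equiv0$ or $Q<0$, according to the sign of the lowest eigenvalue of $P$. So for $Y>0$ only the negative case remained. In the classical Yamabe problem, the negative case is the easy one.

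Hang also reports examples with $n\ge5$ and $Y<0$ in which no conformal metric has $Q>0$, $Q\equiv0$ or $Q<0$ (reference [Z] of [H]; I rely on his account). These are the only earlier counterexamples I know. By his trichotomy, this sign obstruction cannot occur when $Y>0$.

For $k\ge3$, existence theorems under positivity assumptions on $P_g$ and its Green's function are proved in [MV, MN]. For $n=4$, Djadli and Malchiodi [DM], extending Chang and Yang [CY], proved existence when $\ker P=\mathbb R$ and $\int Q$ is not a positive integer multiple of $16\pi^2$. For $n=3$ see [HY2].

### New results

Fix $\Lambda\ge1$. Call a measurable function $f$ *admissible* if $\lambda\le f\le\Lambda\lambda$ for some constant $\lambda\ge0$. Call $g$ *$\Lambda$-obstructed* if the following two conditions hold.

- **(O1)** $P_gw<0$ for some smooth $w>0$.
- **(O2)** If $f$ is admissible and $u\in H^k(M)$ is a nonnegative weak solution of $P_gu+fu^p=0$, then $u=0$.

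Both conditions are conformally invariant. By (O1), no conformal metric has $Q\ge0$, since $\int wP_gu=\int uP_gw<0$ for $u>0$. By (O2), no conformal metric has $Q<0$ with $\max|Q|\le\Lambda\min|Q|$. In particular, **an obstructed metric is not conformal to any metric of constant $Q$-curvature.**

We regard the curvature tensor $\mathrm{Rm}$ as a quadratic form on bivectors. We write $\odot$ for the Kulkarni–Nomizu product, so that the unit sphere has $\mathrm{Rm}=\frac12g\odot g$.

**Theorem A.** *Let $k\ge2$, let $M$ be any closed manifold of dimension $n>2k$, and let $\Lambda\ge1$.*

1. *The $\Lambda$-obstructed metrics form an open set in the $C^k$ topology.*
2. *For every metric $g$, every $\alpha\in(0,1)$ and every $\eta>0$, there is a $\Lambda$-obstructed metric $\tilde g$ with*
$$\|\tilde g-g\|_{C^{k-1,\alpha}}<\eta,\qquad \mathrm{Rm}_{\tilde g}\ge \mathrm{Rm}_g-\eta\,g\odot g .$$

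For small $\eta$, these two inequalities preserve positivity of the scalar, Ricci and sectional curvatures and of the curvature operator. Taking $k=2$ gives the following.

**Corollary B.** *On every closed manifold of dimension $n\ge5$, the constant $Q$-curvature problem has no solution for a nonempty $C^2$-open set of metrics. If the manifold admits positive scalar curvature, these metrics can be chosen with positive scalar curvature. On $S^n$ they can be chosen with positive curvature operator and arbitrarily $C^{1,\alpha}$-close to the round metric.*

Here $C^{1,\alpha}$ cannot be replaced by $C^2$. The conditions $Y>0$ and $P>0$ are $C^2$-open, hold for the round sphere, and imply solvability.

**Theorem C.** *There are closed Riemannian manifolds of dimensions three and four that are not conformal to any metric of constant $Q$-curvature.*

The four-dimensional example has $\int Q=0$. So the kernel hypothesis of [DM] cannot be removed.

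### Method

In §§2–3 we find a potential $V>0$ for which $(P_g-V)u+fu^p=0$ has no nontrivial nonnegative solution. The potential is concentrated on a hypersurface. A barrier with a double zero on the hypersurface forces $u^p$ into a thinner layer than the energy estimate allows.

In §§4–5 we show that $P_g-V$ is a limit of the GJMS operators of rapidly oscillating metrics, and that non-existence is inherited by these metrics.

The oscillations are in the spirit of Nash's corrugations, and Proposition 4.3 is an analogue of Lohkamp's theorem on decreasing scalar curvature [Lo]. The barrier is modelled on the correctors for perforated domains of Cioranescu and Murat [CM]. Theorem C realizes obstructions from $\ker P$ of the type studied in [Go, CGJP].

## 2. A barrier with a double zero

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $S$ be the unit sphere in $\mathbb R^n$.

**Lemma 2.1.** *There is a radial function $\Psi\in C^{2k-2}(\mathbb R^n)$, smooth on $\{|x|\le1\}$ and on $\{|x|\ge1\}$, such that for some $c,C>0$:*

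1. *$\Psi=0$ on $S$, and $\Psi\ge c\min\{1,(|x|-1)^2\}$;*
2. *$(-\Delta)^k\Psi\ge c\langle x\rangle^{-n-1}$ off $S$;*
3. *$|\nabla^j(\Psi-1)|\le C\langle x\rangle^{-m-1-j}$ off $S$, for $0\le j\le2k$.*

*Proof.* Let $U(x)=\gamma\int_S|x-y|^{-m}\,dy$, where $dy$ is the uniform probability measure and $\gamma$ is chosen so that $U=1$ on $S$. The function $U$ is bounded and radial, and $(-\Delta)^kU$ is a multiple of surface measure on $S$. Near $S$ this is an ODE of order $2k$ with a point source. Hence $U\in C^{2k-2}$, and $U$ is smooth up to $S$ from each side. Since $U$ is superharmonic, $\gamma=U(0)\ge1$.

For $y\in S$ and $\omega=x/|x|$ we have $|x-y|^2\ge|x|\,|\omega-y|^2$. Thus $U\le|x|^{-m/2}$, and
$$\Psi_0:=1+|x|^{-m}-2U\ge(1-|x|^{-m/2})^2 .$$
Since $k\ge2$, the function $\Psi_0$ is $C^2$ near $S$. On $S$ it satisfies $\Psi_0=\partial_r\Psi_0=0$ and $\partial_r^2\Psi_0>0$. It remains to remove the pole at the origin and the $|x|^{-m}$ term at infinity, and to achieve (2).

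The function $(-\Delta)^k\langle x\rangle^{-m}$ is a positive multiple of $\langle x\rangle^{-n-2k}$. Also
$$(-\Delta)^k|x|^{-m-1}=\prod_{j=0}^{k-1}(m+1+2j)(2k-3-2j)\cdot|x|^{-n-1},$$
and exactly one factor in this product is negative. So for small $\kappa\in(0,\frac12)$, the function $\Theta=\langle x\rangle^{-m}-\kappa\langle x\rangle^{-m-1}$ satisfies
$$\Theta\ge\tfrac12\langle x\rangle^{-m},\qquad(-\Delta)^k\Theta\ge c\langle x\rangle^{-n-1}.$$

Put $\Theta_s(x)=s^{-m}\Theta(x/s)$. As $s\to0$, we have $\Theta_s\to|x|^{-m}$ in $C^2(\{|x|\ge r_0\})$ for each $r_0>0$, and $\Theta_{1/s}\to0$ in $C^2(\mathbb R^n)$. Define
$$\Psi_s=a_s+b_s\Theta_s+(2\gamma-b_s)\Theta_{1/s}-2U,$$
with constants $a_s,b_s$ chosen so that $\Psi_s=\partial_r\Psi_s=0$ on $S$. This linear system is nonsingular for small $s$, and $(a_s,b_s)\to(1,1)$. So $a_s$, $b_s$ and $2\gamma-b_s$ are positive for small $s$.

Fix $r_0$ so small that $b_s\Theta_s\ge2U$ on $\{|x|\le r_0\}$ for all small $s$. There $\Psi_s\ge a_s$. On $\{|x|\ge r_0\}$ we have $\Psi_s\to\Psi_0$ in $C^2$. Hence $\Psi=\Psi_s/a_s$ satisfies (1) for small $s$.

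It satisfies (2) because both multiples of $\Theta$ have positive coefficients. Finally, $\Theta_s$, $\Theta_{1/s}$ and $U/\gamma$ all equal $|x|^{-m}+O(|x|^{-m-1})$ at infinity, with the corresponding bounds for derivatives. The leading terms cancel, which gives (3). ∎

**Proposition 2.2.** *Let $L$ be a differential operator on $(M,g)$ with smooth coefficients and leading part $(-\Delta)^k$. There are a finite disjoint union $\Sigma$ of geodesic spheres and a function $\psi\in H^k(M)$ such that*
$$\psi|_\Sigma=0,\qquad\psi\ge c\operatorname{dist}(\cdot,\Sigma)^2,\qquad L\psi=a-b\,\delta_\Sigma .$$
*Here $c>0$, $\delta_\Sigma$ is surface measure, $a$ and $b$ are bounded functions, and $a\ge1$.*

*Proof.* Let $\{x_i\}$ be a maximal $\sigma$-separated set, with $\sigma$ small. It has $O(\sigma^{-n})$ points. Define $r$ by
$$r^{m+1}=\sigma^{n+1/2}.$$
Since $m+1<n$, we have $r/\sigma\to0$ as $\sigma\to0$. The constants in the estimates below do not depend on $\sigma$.

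Let $d_i=\operatorname{dist}(\cdot,x_i)$, and regard $\Psi$ as a function of the radius. Fix a cutoff $\chi$ that equals $1$ near $0$ and is supported below the injectivity radius. Put
$$\varphi_i=\chi(d_i)\big(\Psi(d_i/r)-1\big),\qquad\psi_0=1+\sum_i\varphi_i,\qquad\Sigma=\bigcup_i\{d_i=r\}.$$
Off $\Sigma$ we have $|\nabla^l\varphi_i|\le Cr^{m+1}(r+d_i)^{-m-1-l}$ for $l\le2k$. In normal coordinates at $x_i$, the operator $L$ differs from the Euclidean $(-\Delta)^k$ by $O(d_i)\partial^{2k}$ and bounded lower-order terms. Hence, off $\Sigma$,
$$L\varphi_i\ge r^{m+1}\big[c(r+d_i)^{-n-1}-C(r+d_i)^{-n}\big]\ge r^{m+1}\big[c'(r+d_i)^{-n-1}-C'\big].$$

Consider a point $x$ whose nearest net point is $x_i$. Then $r+d_i\le2\sigma$, so $r^{m+1}(r+d_i)^{-n-1}\ge c\sigma^{-1/2}$. The negative terms sum to $O(r^{m+1}\sigma^{-n})=O(\sigma^{1/2})$, and $L1$ is bounded. So for small $\sigma$,
$$L\psi_0\ge c\,r^{m+1}(r+d_i)^{-n-1}\ge c'\sigma^{-1/2}\quad\text{off }\Sigma. \tag{2.1}$$

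At the same point, $d_j\ge\sigma/2$ for $j\ne i$. The balls $B(x_j,\sigma/2)$ are disjoint, so
$$\sum_{j\ne i}d_j^{-m-1}\le C\sigma^{-n}\int_M\operatorname{dist}(x,y)^{-m-1}\,dv(y)\le C\sigma^{-n}.$$
Therefore $e_i=\sum_{j\neq i}\varphi_j$ satisfies
$$|\nabla^le_i(x)|\le C\sigma^{1/2-l},\qquad 0\le l\le2k. \tag{2.2}$$

Let $\chi_1$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Set
$$\psi=\psi_0-\sum_i\chi_1(d_i/r)\,e_i .$$
By (2.2), the correction changes $L\psi_0$ by $O(\sigma^{1/2}r^{-2k})$, and only on the balls $B(x_i,3r)$. On these balls (2.1) gives $L\psi_0\ge cr^{-2k}$. Thus $L\psi\ge1$ off $\Sigma$ for small $\sigma$.

On $B(x_i,2r)$ we have $\psi=\Psi(d_i/r)$ exactly. Outside these balls, $\psi\ge c-C\sigma^{1/2}>0$. Now fix $\sigma$. The function $\psi$ is $C^{2k-2}$ and smooth up to $\Sigma$ from each side. So $\psi\in H^k$, and the singular part of $L\psi$ is a bounded function times $\delta_\Sigma$. ∎

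## 3. A potential that excludes nonnegative solutions

Let $\mathcal E$ be a bounded symmetric bilinear form on $H^k(M)$, and let $\mu$ be a Riemannian measure. Say that $(\mathcal E,\mu)$ has **property (N)** if, for every admissible $f$, the only nonnegative $u\in H^k$ with
$$\mathcal E(u,v)+\int fu^pv\,d\mu=0\quad\text{for all }v\in H^k \tag{3.1}$$
is $u=0$. The integral makes sense because $H^k\subset L^{p+1}$. Condition (O2) is property (N) for $\mathcal E_g(u,v)=\int vP_gu\,dv_g$ and $\mu=dv_g$.

Fix $g$. Choose a constant $V_0>0$ so that $L=P_g-V_0$ satisfies $L1<0$. Let $\Sigma$ and $\psi$ be given by Proposition 2.2.

**Proposition 3.1.** *For all large $\tau$, the form $\langle Lu,v\rangle-\tau\int_\Sigma uv$ has property (N) with $\mu=dv_g$.*

*Proof.* Suppose that $u\ge0$, $u\ne0$, solves (3.1). Write
$$d=\operatorname{dist}(\cdot,\Sigma),\qquad N_s=\{d<s\},\qquad I=\int_\Sigma u.$$
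The constants below are independent of $\tau$, $u$ and $f$.

*Step 1: two test functions.* Taking $v=1$ and using $L1<0$ gives
$$\tau I\le\int fu^p. \tag{3.2}$$
Taking $v=\psi$, which vanishes on $\Sigma$, gives $\int au+\int fu^p\psi=\int_\Sigma bu$. Hence
$$\int u+\int fu^pd^2\le CI. \tag{3.3}$$
So $I>0$, and then $f\not\equiv0$ by (3.2). After multiplying $u$ by a constant and rescaling $f$, we may assume $1\le f\le\Lambda$.

*Step 2: the mass of thin layers.* Let $t$ be the signed distance to $\Sigma$, smooth on a fixed neighbourhood $N_{2t_0}$. For $0<s<t_0$, let $Z(t)$ solve
$$(-1)^kZ^{(2k)}=s^{-1}\mathbf 1_{\{|t|<s\}},\qquad Z(0)=\dots=Z^{(2k-1)}(0)=0.$$
Then $|Z^{(j)}|\le|t|^{2k-1-j}$ for $j\le2k-1$. Let $\zeta$ be the product of $Z(t)$ with a fixed cutoff that equals $1$ on $N_{t_0}$ and is supported in $N_{2t_0}$. Uniformly in $s$,
$$|\zeta|\le Cd^2,\qquad|L\zeta-s^{-1}\mathbf 1_{N_s}|\le C.$$
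Taking $v=\zeta$ and using (3.3), we obtain
$$\int_{N_s}u\le CsI\qquad(0<s<t_0). \tag{3.4}$$

*Step 3: the energy.* Put $\ell=\tau^{-1/(2k-1)}$ and $E=\int u^{p+1}$. For every $\epsilon>0$, interpolation and scaling on an interval give
$$w(0)^2\le\epsilon\,\ell^{2k-1}\int_0^\ell|w^{(k)}|^2+C_\epsilon\,\ell^{-1}\int_0^\ell w^2 .$$
Applying this along the normal geodesics of $\Sigma$ gives
$$\tau\int_\Sigma u^2\le C\epsilon\|u\|_{H^k}^2+C_\epsilon\,\ell^{-2k}\int_{N_\ell}u^2.$$
Take $v=u$ in (3.1), use Gårding's inequality for $L$, and fix $\epsilon$ small. This yields
$$E\le C\ell^{-2k}\int_{N_\ell}u^2+C\int_M u^2 .$$
For any set $X$, Hölder's inequality gives $\int_Xu^2\le E^{1/p}(\int_Xu)^{1-1/p}$. With (3.3) and (3.4), we get
$$E^{1-1/p}\le C\ell^{-2k}(\ell I)^{1-1/p}+CI^{1-1/p}\le C\tau\,\ell^{-1/p}I^{1-1/p}. \tag{3.5}$$

*Step 4: the contradiction.* Let $0<\rho<t_0$. By Hölder's inequality, (3.4) and (3.5),
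$$\int_{N_\rho}u^p\le E^{1-1/p}\Big(\int_{N_\rho}u\Big)^{1/p}\le C\tau(\rho/\ell)^{1/p}I .$$
By (3.3), $\int_{M\setminus N_\rho}u^p\le C\rho^{-2}I$. Inserting both bounds in (3.2) and dividing by $\tau I$ gives
$$1\le C\Lambda\big[(\rho/\ell)^{1/p}+\tau^{-1}\rho^{-2}\big].$$
Since $k\ge2$, we have $\ell\ge\tau^{-1/3}$. With $\rho=\tau^{-2/5}$, the bracket is at most $\tau^{-1/(15p)}+\tau^{-1/5}$. This is a contradiction for large $\tau$. ∎

**Lemma 3.2 (stability).** *Suppose that $(\mathcal E,\mu)$ has property (N) and that $d\mu_j/d\mu\to1$ uniformly. Let $\mathcal E_j$ be bounded symmetric forms such that*

- **(S1)** *$\mathcal E_j(u,u)\ge c\|u\|^2_{H^k}-C\|u\|_{L^2}^2$, with $c,C>0$ independent of $j$;*
- **(S2)** *$\mathcal E_j(\varphi,\cdot)\to\mathcal E(\varphi,\cdot)$ in the norm of $(H^k)^*$, for each smooth $\varphi$.*

*Then $(\mathcal E_j,\mu_j)$ has property (N) for all large $j$.*

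*Proof.* Otherwise, along a subsequence, there are nonzero solutions $u_j\ge0$ with $\lambda_j\le f_j\le\Lambda\lambda_j$. Rescale $u_j$ and $f_j$ so that $\|u_j\|_{L^2}=1$. Testing with $u_j$ gives
$$c\|u_j\|_{H^k}^2+\lambda_j\int u_j^{p+1}d\mu_j\le C.$$
The integral is bounded below by Hölder's inequality, so both $\|u_j\|_{H^k}$ and $\lambda_j$ are bounded.

Along a further subsequence, $u_j\to u$ weakly in $H^k$ and strongly in $L^2$ and $L^p$, and $f_j$ converges weak-$*$ in $L^\infty$ to an admissible $f$. By (S2), equation (3.1) holds for smooth $v$, and hence for all $v\in H^k$. Since $u\ge0$ and $\|u\|_{L^2}=1$, this contradicts (N). ∎

**Corollary 3.3.** *There is a smooth $V>0$ such that $P_g1-V<0$ and the form $\mathcal E_g(u,v)-\int Vuv\,dv_g$ has property (N) with $\mu=dv_g$.*

*Proof.* Fix $\tau$ as in Proposition 3.1. Let $\beta\in C_c^\infty(-1,1)$ be nonnegative with integral $1$, and put $V=V_0+\tau s^{-1}\beta(t/s)$. Since $\|u\|_{L^2(N_s)}\le Cs^{1/2}\|u\|_{H^1}$,
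$$\Big|\int_M s^{-1}\beta(t/s)uv-\int_\Sigma uv\Big|\le C\int_{N_s}\big(|uv|+|\nabla(uv)|\big)\le Cs^{1/2}\|u\|_{H^1}\|v\|_{H^1}.$$
By Lemma 3.2, every sufficiently small $s$ works. ∎

## 4. Producing the potential by oscillating the metric

By naturality and homogeneity, $P_gu$ is given in coordinates by a universal finite sum of terms
$$a(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_s}g\;\partial^\beta u,\qquad|\alpha_1|+\dots+|\alpha_s|+|\beta|=2k, \tag{4.1}$$
where $a$ is a smooth function of the matrix $(g_{ij})$. A bar will denote the mean of a $2\pi$-periodic function. We first compute one sign.

**Lemma 4.1.** *Let $g_E$ be the flat metric on $\mathbb R^n/2\pi\mathbb Z^n$. Let $h$ be a constant symmetric trace-free matrix with $h_{1i}=0$ for all $i$, and put $g=g_E+t\cos(x_1)h$. Then*
$$P_g1=t^2q(x_1)+O(t^3),\qquad\overline q=-\tfrac12c_*|h|^2,$$
*where $c_*>0$ depends only on $n$ and $k$.*

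*Proof.* We use the description of $P_g$ by the Poincaré metric [FG, GZ]. Since $2k<n$, there is a family $g_r=g+r^2g^{(2)}+\dots+r^{2k}g^{(2k)}$, natural in $g$, such that $g_+=r^{-2}(dr^2+g_r)$ satisfies $\operatorname{Ric}(g_+)+ng_+=O(r^{2k})$.

Write $'=\partial_r$ and $\nu=\frac12\log(\det g_r/\det g)=\sum_{j\ge1}\nu_jr^{2j}$. With traces and norms taken in $g_r$, the tangential and normal Einstein equations are
$$rg_r''+(1-n)g_r'-(\operatorname{tr}g_r')g_r-rg_r'g_r^{-1}g_r'+\tfrac r2(\operatorname{tr}g_r')g_r'-2r\operatorname{Ric}(g_r)=O(r^{2k+1}), \tag{4.2}$$
$$\nu''-\nu'/r=-\tfrac14|g_r'|^2+O(r^{2k}). \tag{4.3}$$
Equation (4.2) determines the coefficients $g^{(2j)}$ recursively.

Conjugating $\Delta_{g_+}+\frac{n^2}4-k^2$ by $r^{m/2}$ gives the operator
$$\mathcal DF=r^2F''+(1-2k)rF'+r\nu'\big(\tfrac m2F+rF'\big)+r^2\Delta_{g_r}F .$$
Given $\varphi$, there is a unique $F=\varphi+\sum_{j=1}^{k-1}F_jr^{2j}$ with $\mathcal DF=O(r^{2k})$. By [GZ],
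$$P_g\varphi=(-1)^k4^{k-1}((k-1)!)^2\cdot[r^{2k}]\,\mathcal DF, \tag{4.4}$$
where $[r^{2k}]$ denotes the coefficient of $r^{2k}$. The constant is fixed by the leading term $(-\Delta)^k$.

The tensor $\cos(x_1)h$ is trace-free and divergence-free, so its linearized Ricci tensor is $\frac12\cos(x_1)h$. Linearizing (4.2) gives
$$g_r=g_E+t\,y(r)\cos(x_1)h+O(t^2),\qquad y=\sum_{j=0}^ky_jr^{2j},$$
where $y_0=1$ and $2j(2j-n)y_j=y_{j-1}$. Because $2k<n$, the coefficient $y_j$ has sign $(-1)^j$.

Since $h$ is trace-free, $\nu=O(t^2)$. Equation (4.3) gives
$$4k(k-1)\nu_k=-t^2|h|^2\cos^2(x_1)\sum_{i+j=k}ij\,y_iy_j+O(t^3).$$
For $\varphi=1$, every $F_j$ is $O(t^2)$, so
$$[r^{2k}]\,\mathcal DF=km\,\nu_k+\Delta_{g_E}F_{k-1}+O(t^3).$$
The Laplacian term has mean zero. By (4.4), the lemma holds with
$$c_*=4^{k-2}(k-1)!\,(k-2)!\;m\sum_{i+j=k}ij\,|y_iy_j|>0.\qquad∎$$

For $k=2$ this gives $c_*=\frac{n-4}{4(n-2)^2}$. The same value follows directly from the term $-2|A|^2$ in (1.1).

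Fix a smooth $2\pi$-periodic function $z$ with $\overline z=0$ and $\overline{(z^{(k)})^2}=1$.

**Lemma 4.2.** *Let $\phi\in C^\infty(M)$. Let $h$ be a smooth symmetric 2-tensor with $\operatorname{tr}_gh=0$, $h(\nabla\phi,\cdot)=0$, and $d\phi\ne0$ on $\operatorname{supp}h$. Put*
$$g_\epsilon=g+\epsilon^kz(\phi/\epsilon)\,h .$$
*There are metrics $\hat g_\epsilon$, conformal to $g_\epsilon$, with $\|\hat g_\epsilon-g_\epsilon\|_{C^k}=O(\epsilon)$ and*
$$P_{\hat g_\epsilon}1=P_g1-c_*|h|^2|d\phi|^{2k}+O(\epsilon)\quad\text{uniformly on }M.$$

*Proof.* Let $\mathcal Z$ be the space of smooth functions $q(x,\theta)$ that are $2\pi$-periodic with mean zero in $\theta$ and vanish for $x\notin\operatorname{supp}h$.

Expand $P_{g_\epsilon}1$ in powers of $g_\epsilon-g$, using (4.1). A term of degree $s$ in which $i\le2k$ derivatives fall on the function $z$ is $O(\epsilon^{sk-i})$. Up to $O(\epsilon)$, only $P_g1$, the linear terms, and the quadratic terms with $i=2k$ remain. The linear terms have mean zero in $\theta=\phi/\epsilon$.

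The terms with $i=2k$ have the form
$$\epsilon^{-k}b_0\,z^{(2k)}+\sum_{j+l=2k}b_{jl}\,z^{(j)}z^{(l)},$$
where the coefficients depend only on the values of $g$, $h$ and $d\phi$ at the point. Integration by parts in $\theta$ shows that the sum has mean $b\,\overline{(z^{(k)})^2}$, with $b$ independent of $z$. We may therefore compute $b_0$ and $b$ with constant data and $z=\cos$. Lemma 4.1 gives $b_0=0$ and $b=-c_*|h|^2|d\phi|^{2k}$. Thus
$$P_{g_\epsilon}1=P_g1-c_*|h|^2|d\phi|^{2k}+\sum_{j=1-k}^0\epsilon^jq_j(x,\phi/\epsilon)+O(\epsilon),\qquad q_j\in\mathcal Z .$$

We remove the oscillating sum by a conformal factor. For $W\in\mathcal Z$,
$$P_g[W(x,\phi/\epsilon)]=\sum_{i=0}^{2k}\epsilon^{-i}(T_iW)(x,\phi/\epsilon).$$
The $T_i$ are differential operators with coefficients independent of $\theta$, so they preserve $\mathcal Z$. The operator $T_{2k}=(-1)^k|d\phi|^{2k}\partial_\theta^{2k}$ is invertible on $\mathcal Z$. We can therefore choose $W_{k+1},\dots,W_{2k}\in\mathcal Z$ in succession so that $w=\sum_{j=k+1}^{2k}\epsilon^jW_j(x,\phi/\epsilon)$ satisfies
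$$P_gw=-\sum_{j=1-k}^0\epsilon^jq_j(x,\phi/\epsilon)+O(\epsilon).$$
Since $\partial^lw=O(\epsilon^{k+1-l})$ and $\partial^l(g_\epsilon-g)=O(\epsilon^{k-l})$, formula (4.1) gives $(P_{g_\epsilon}-P_g)w=O(\epsilon)$.

Take $\hat g_\epsilon=(1+w)^{4/m}g_\epsilon$. Then $P_{\hat g_\epsilon}1=(1+w)^{-p}P_{g_\epsilon}(1+w)$, which has the required form. ∎

**Proposition 4.3.** *Let $g$ be a metric, $V>0$ a smooth function, and $\eta>0$. There are metrics $g_j$, bounded in $C^k$ and converging to $g$ in $C^{k-1}$, such that*
$$P_{g_j}1\to P_g1-V\quad\text{uniformly}.$$
*Moreover, there are metrics $\tilde g_j$ conformal to $g_j$, also bounded in $C^k$ and converging to $g$ in $C^{k-1}$, with $\mathrm{Rm}_{\tilde g_j}\ge\mathrm{Rm}_g-\eta\,g\odot g$ for large $j$.*

*Proof.* Choose smooth functions $\chi_1,\dots,\chi_N$, each supported in a chart, with $\sum\chi_i^2=1$. Let $\phi_i\in C^\infty(M)$ agree with the first coordinate near $\operatorname{supp}\chi_i$.

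Starting from $g$, apply Lemma 4.2 $N$ times. At step $i$, let $e^1,\dots,e^n$ be the Gram–Schmidt orthonormalization of the coordinate coframe in the current metric. Use the phase $\phi_i$ and the tensor
$$h_i=\chi_i\Big(\frac V{2c_*}\Big)^{1/2}|d\phi_i|^{-k}\,(e^2\otimes e^2-e^3\otimes e^3), \tag{4.5}$$
with the norm taken in the current metric. This step lowers $P1$ by $\chi_i^2V$, up to an error $O(\epsilon_i)$.

As long as the current metric lies between $g/2$ and $2g$, we have $-Bg\le h_i\le Bg$. Here $B$ is independent of $z$ and of the earlier parameters. So step $i$ changes the metric by $O(\epsilon_i)$ in $C^{k-1}$, and by at most $CB\|z^{(k)}\|_\infty+O(\epsilon_i)$ in $C^k$. The $O(\epsilon_i)$ terms depend on the earlier steps. Choose $\epsilon_1,\dots,\epsilon_N$ in order so that the $\epsilon_i$ and all these errors are below $1/j$. For large $j$ this defines $g_j$.

If $k\ge3$, then $g_j\to g$ in $C^2$, and we take $\tilde g_j=g_j$.

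If $k=2$, the coordinate formula for curvature gives
$$\mathrm{Rm}_{g_j}=\mathrm{Rm}_g-\tfrac12\sum_iz''(\phi_i/\epsilon_i)\,h_i\odot d\phi_i^2+o(1). \tag{4.6}$$
Choose $z''$ to be an odd bump with short support and mean square $1$. Then there is a smooth periodic $\beta\ge|z''|$ whose mean $\overline\beta$ is as small as we wish. Let $\zeta$ be periodic with $\zeta''=\overline\beta-\beta$, and put
$$\omega_j=\tfrac B2\sum_i\epsilon_i^2\,\zeta(\phi_i/\epsilon_i),\qquad\tilde g_j=e^{2\omega_j}g_j .$$
The functions $\omega_j$ are bounded in $C^2$ and tend to $0$ in $C^1$. Hence $\mathrm{Rm}_{\tilde g_j}=\mathrm{Rm}_{g_j}-g\odot\nabla^2\omega_j+o(1)$, that is,
$$\mathrm{Rm}_{\tilde g_j}=\mathrm{Rm}_g+\tfrac12\sum_i(B\beta g-z''h_i)\odot d\phi_i^2-\tfrac B2\,\overline\beta\sum_ig\odot d\phi_i^2+o(1),$$
with $\beta$ and $z''$ evaluated at $\phi_i/\epsilon_i$. The first sum is nonnegative, because the Kulkarni–Nomizu product of nonnegative tensors is nonnegative. The remaining term is at least $-\frac\eta2g\odot g$ if $\overline\beta$ was chosen small enough. ∎

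## 5. Proof of Theorem A

Localize $\mathcal E_g(u,v)=\int vP_gu\,dv_g$ by a partition of unity and use (4.1). Whenever a factor carries $k+l$ derivatives with $l>0$, integrate by parts $l$ times. The other factors carried $k-l$ derivatives in total, so afterwards no factor carries more than $k$. Thus $\mathcal E_g(u,v)$ is a finite sum of terms
$$\int a_{\alpha\beta}(x,g,\dots,\partial^kg)\,\partial^\alpha u\,\partial^\beta v\,dx,\qquad|\alpha|,|\beta|\le k. \tag{5.1}$$
When $|\alpha|=|\beta|=k$, the coefficient contains no derivatives of $g$.

**Openness.** Let $g$ be obstructed, and let $g_j\to g$ in $C^k$. By (5.1), $\mathcal E_{g_j}\to\mathcal E_g$ in norm. So Lemma 3.2 gives (O2) for large $j$.

For (O1), let $w>0$ satisfy $P_gw<0$, and fix $q>n$. Choose $K$ so large that $P_g+K:W^{k,q}\to W^{-k,q}$ is an isomorphism. By (5.1), the forms $\int v(P_{g_j}+K)u\,dv_{g_j}$ converge in norm on $W^{k,q}\times W^{k,q'}$. So for large $j$ the equation
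$$(P_{g_j}+K)w_j=(P_g+K)w$$
has a smooth solution, and $w_j\to w$ in $W^{k,q}\subset C^0$. For large $j$ we then have $w_j>0$ and $P_{g_j}w_j=P_gw+K(w-w_j)<0$.

**Density.** Given $g$, take $V$ from Corollary 3.3. Then take $g_j$ and $\tilde g_j$ from Proposition 4.3. For large $j$ we have $P_{g_j}1<0$, which is (O1). To obtain (O2), we check the hypotheses of Lemma 3.2 for $\mathcal E_{g_j}$, with limit $\mathcal E_g(u,v)-\int Vuv\,dv_g$.

*(S1).* Since $g_j$ is bounded in $C^k$ and converges uniformly, (5.1) gives
$$|\mathcal E_{g_j}(u,u)-\mathcal E_g(u,u)|\le o(1)\|u\|_{H^k}^2+C\|u\|_{H^k}\|u\|_{H^{k-1}}.$$
Gårding's inequality for $P_g$ and interpolation give (S1) for large $j$.

*(S2).* Fix a smooth $\varphi$. The terms of (4.1) with $\beta=0$ sum to $\varphi P_{g_j}1$, which converges uniformly to $\varphi(P_g1-V)$. Every other term has at most $2k-1$ derivatives on the metric. We claim that each of them, multiplied by the volume density and a cutoff, converges in $(H^k)^*$ to the corresponding term for $g$.

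If no metric factor carries more than $k-1$ derivatives, the convergence is uniform. Otherwise the term is $F_j\,\partial^\alpha g_j$, where $|\alpha|=k-1+l$ with $1\le l\le k$, and $F_j$ involves at most $k-l$ derivatives of $g_j$. So $F_j$ is bounded in $C^l$ and converges uniformly to the corresponding expression $F$ for $g$. Integrating by parts $l$ times gives
$$\Big|\int F_j\,\partial^\alpha(g_j-g)\,v\,dx\Big|\le C\|g_j-g\|_{C^{k-1}}\|v\|_{H^k}.$$
Also $(F_j-F)\partial^\alpha g\to0$ uniformly. This proves the claim, and hence (S2).

So $g_j$ is $\Lambda$-obstructed for large $j$, and so is the conformal metric $\tilde g_j$. By interpolation, $\tilde g_j\to g$ in $C^{k-1,\alpha}$. The curvature bound is part of Proposition 4.3. ∎

## 6. Dimensions three and four

Now $n\in\{3,4\}$, and $P$ and $Q$ are given by (1.1). We need a version of the oscillation with parameters.

**Lemma 6.1.** *Let the metrics $g_a$ and the functions $V_a>0$ depend continuously, in $C^\infty$, on a parameter $a$ in a compact rectangle. There are continuous families $g_{a,j}$ converging to $g_a$ in $C^1$ such that*
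$$\int Q_{g_{a,j}}v\,dv_{g_{a,j}}\to\int(Q_{g_a}-V_a)v\,dv_{g_a},$$
$$\mathcal E_{g_{a,j}}(u,v)\to\mathcal E_{g_a}(u,v)-\tfrac{n-4}2\int V_auv\,dv_{g_a}.$$
*All convergence is uniform in $a$, and uniform for $u,v$ in the unit ball of $H^2$.*

*Proof.* Consider $g+\epsilon^2z(\phi/\epsilon)h$, with $z$, $\phi$ and $h$ as in Lemma 4.2 for $k=2$. Taking traces in the curvature formula (4.6) shows that $J$ changes by $O(\epsilon)$, while $A$ changes by
$$-\frac{z''(\phi/\epsilon)}{2(n-2)}\,|d\phi|^2h+O(\epsilon).$$
Iterate as in (4.5), with $c_*$ replaced by $\frac1{2(n-2)^2}$ and with each $\epsilon_i$ independent of $a$. The resulting families are bounded in $C^2$ and converge in $C^1$. Uniformly in $a$, we have $J_j\to J$ in $C^0$, and
$$A_j\rightharpoonup A,\qquad2|A_j|^2\rightharpoonup2|A|^2+V_a\qquad\text{weak-}*\text{ in }L^\infty.$$

Now use the formulas
$$\int Qv=\int-J\Delta v+\big(\tfrac n2J^2-2|A|^2\big)v,$$
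$$\mathcal E_g(u,v)=\int\Delta u\,\Delta v-(4A-(n-2)Jg)(\nabla u,\nabla v)+\tfrac{n-4}2\int Q\,uv.$$
The weakly convergent coefficients are paired only with $v$, $uv$ and $\nabla u\otimes\nabla v$. By Rellich's theorem these range over precompact subsets of $L^1$, so the convergence is uniform. ∎

By this norm convergence of the forms, each eigenvalue converges uniformly in $a$. Normalized eigenfunctions of simple eigenvalues converge in $H^2$, up to sign, also uniformly in $a$.

We will use the Poincaré–Miranda theorem. It says that two continuous functions on a rectangle have a common zero if the first has opposite signs on one pair of opposite sides and the second has opposite signs on the other pair.

### Proof of Theorem C for $n=4$

Let $N_1$ be a hyperbolic surface of genus two with a separating geodesic so short that its first positive Laplace eigenvalue satisfies $\mu_1<\frac14$. The next eigenvalue exceeds $\frac14$ by [OR], so $\mu_1$ is simple. Let $\varphi$ be its eigenfunction. Let $N_2$ be the Bolza surface, whose first positive eigenvalue at curvature $-1$ exceeds $3$ [J].

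For $t\in[\frac12,1]$, let $g_t$ be the product metric on $N_1\times N_2$ whose factors have curvatures $-1$ and $-t$. By (1.1),
$$Q_{g_t}=\tfrac13(4t-1-t^2)>0.$$
If $\mu$ and $\nu$ range over the eigenvalues of $-\Delta$ on the two factors, the eigenvalues of $P_{g_t}$ are
$$(\mu+\nu)^2-\tfrac23(2t-1)\mu-\tfrac23(2-t)\nu .$$
When $\nu\ne0$ we have $\nu\ge\frac32$, and this expression is at least $\frac34$. Put $t_*=\frac12+\frac34\mu_1$. For $t$ near $t_*$, the lowest eigenvalue of $P_{g_t}$ on functions of mean zero is therefore $\frac43\mu_1(t_*-t)$. On that subspace it is simple, with eigenfunction $\varphi$.

Fix a small $\kappa>0$. Apply Lemma 6.1 on a small rectangle centred at $(t,s)=(t_*,0)$, with
$$V_{t,s}=Q_{g_t}-s-\kappa\varphi>0 .$$
The total $Q$-curvature converges to $s\operatorname{Vol}(g_t)$. The lowest eigenvalue on functions of mean zero converges to $\frac43\mu_1(t_*-t)$.

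By Poincaré–Miranda, for large $j$ there is a parameter $(t_j,s_j)$ at which both quantities vanish. Necessarily $(t_j,s_j)\to(t_*,0)$. The corresponding metrics $g_j$ have $\int Q_{g_j}=0$, and there are $\varphi_j\in\ker P_{g_j}$ with $\varphi_j\to\varphi$ in $H^2$. Hence
$$\int Q_{g_j}\varphi_j\,dv_{g_j}\to\kappa\int\varphi^2\,dv_{g_{t_*}}>0. \tag{6.1}$$

In dimension four, $e^{4w}Q_{e^{2w}g}=Q_g+P_gw$. If $e^{2w}g_j$ had constant $Q$-curvature, integration would show that the constant is zero. Then $Q_{g_j}=-P_{g_j}w$ would be orthogonal to $\varphi_j$. This contradicts (6.1) for large $j$. ∎

### Proof of Theorem C for $n=3$

Take a closed hyperbolic 3-manifold whose first positive Laplace eigenvalue satisfies $\mu_1<\frac34$. A large cyclic cover of a hyperbolic manifold with positive first Betti number [Mi] will do. By (1.1),
$$P=\Delta^2-\tfrac12\Delta-\tfrac{15}{16}.$$
The lowest eigenfunction of $P$ is constant. The second eigenvalue is $\lambda_2=\mu_1^2+\frac12\mu_1-\frac{15}{16}<0$.

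Let $v_0$ be an eigenfunction for $\lambda_2$, and choose $y$ with $v_0(y)\neq0$. Then $v_0-v_0(y)$ vanishes at $y$ and has Rayleigh quotient less than $\lambda_2$. Cutting it off in a ball of radius $\rho$ about $y$ changes it by $O(\rho^{1/2})$ in $H^2$. So some $v$ that vanishes near $y$ has Rayleigh quotient less than $\lambda_2$. Choose a smooth $\chi\ge0$ with $\chi=1$ near $y$ and $\chi v=0$.

For $\tau\ge0$, the lowest eigenvalue $\lambda(\tau)$ of $P+\tau\chi$ is less than $\lambda_2$, and the second is at least $\lambda_2$. So $\lambda(\tau)$ is simple. Its normalized eigenfunction $\varphi_\tau$ can be chosen continuously in $H^2\subset C^0$, with $\varphi_0>0$.

We claim that $\varphi_T$ changes sign for large $T$. Fix a small ball $B=B(y,\rho)$ on which $\chi=1$, and put $\xi=(\rho^2-\operatorname{dist}(\cdot,y)^2)_+^5\in C^4$. Then $P\xi>0$ at points of $B$ close to $\partial B$. So for large $T$,
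$$(P+T\chi-\lambda(T))\xi>0\quad\text{throughout }B.$$
This function vanishes outside $B$ and is orthogonal to $\varphi_T$. If $\varphi_T$ did not change sign, it would vanish on $B$. But $X=(\varphi_T,\Delta\varphi_T)$ satisfies $|\Delta X|\le C|X|$, so unique continuation [A] would give $\varphi_T\equiv0$. This proves the claim.

Apply Lemma 6.1 to the fixed hyperbolic metric, with
$$V_{\tau,s}=2\big(\tau\chi-\lambda(\tau)+s\big)>0,\qquad0\le\tau\le T,\quad|s|\le|\lambda_2| .$$
The limit operator $P+\frac12V_{\tau,s}$ has simple lowest eigenvalue $s$, with eigenfunction $\varphi_\tau$. Fix a large $j$. The Paneitz operator of $g_{\tau,s,j}$ then has a simple lowest eigenvalue close to $s$, with an eigenfunction uniformly close to $\varphi_\tau$. Both depend continuously on $(\tau,s)$.

Apply Poincaré–Miranda to this eigenvalue and to the minimum of this eigenfunction. We obtain a metric $g$ with
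$$\ker P_g=\mathbb R\varphi,\qquad\varphi\not\equiv0,\qquad\min\varphi=0.$$
A conformal metric $u^{-4}g$ of constant $Q$-curvature would give $P_gu=\lambda u^{-7}$ with $u>0$. Integrating against $\varphi$ forces $\lambda=0$. Then $u$ is a multiple of $\varphi$, which has a zero. This is a contradiction. ∎
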